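\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\T}{{\rm T}}
\newcommand{\bT}{\bar{\rm T}}
\newcommand{\var}{{\rm Var}}
\newcommand{\e}{\varepsilon}
\newcommand{\w}{\omega}
\newcommand{\kC}{\mathcal{C}}
\newcommand{\kE}{\mathcal{E}}
\newcommand{\kF}{\mathcal{F}}
\newcommand{\kG}{\mathcal{G}}
\newcommand{\kL}{\mathcal{L}}
\newcommand{\kN}{\mathcal{N}}
\newcommand{\kR}{\mathcal{R}}
\newcommand{\tn}[1]{{|\kern-0.25ex|\kern-0.25ex|#1|\kern-0.25ex|\kern-0.25ex|}}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{theo}[lem]{Theorem}
\numberwithin{equation}{section}

\begin{document}

\title[A power saving for the variance in the frog model]{A power saving for the variance of the first passage time in the frog model}
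\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the first passage time from $0$ to $x$ in the frog model on $\Z^d$, $d\geq 2$, is concentrated around the time constant on the scale $|x|^{1/2-\e}$, for some $\e>0$. Hence its variance is at most $C|x|^{1-2\e}$, which improves the bound $C|x|/\log|x|$ of Can and Nakajima. Nothing is assumed about the limit shape. The proof combines the Efron--Stein decomposition on many scales with an operation that inserts fresh slabs into the environment. It also gives the same bounds for first passage percolation on $\Z^d$.
\end{abstract}

\section{Introduction}
The frog model describes an infection carried by random walks. One frog is placed on each site of $\Z^d$, and only the frog at the origin is awake. A frog that is awake moves as a simple random walk and wakes up every sleeping frog that it meets. This paper is about the fluctuations of the time at which a distant frog wakes up.

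Telcs and Wormald \cite{TW} showed that the model is recurrent. Alves, Machado and Popov \cite{AMP} treated the waking times as first passage times and obtained a shape theorem. Deviation bounds for these times are due to Kubota \cite{K}, and the exact rate of the upper tail large deviations was found recently in \cite{CKN}.

Here is the precise setting. Let $d\geq2$ and write $|\cdot|$ for the $\ell^1$-norm. Take independent simple random walks $({\rm S}^u_j)_{j\geq0}$ started at the sites $u\in\Z^d$, and put
$$t(u,v)=\inf\{j\geq 0:{\rm S}^u_j=v\}.$$
A \emph{path} is a finite sequence $(x_0,\ldots,x_k)$ of distinct sites, and its \emph{weight} is $\sum_i t(x_{i-1},x_i)$. The first passage time $\T(u,v)$ is the least weight of a path from $u$ to $v$, and a path attaining it is called \emph{optimal}. We set $\T(x)=\T(0,x)$ and $h(x)=\E\T(x)$. Since $\T$ obeys the triangle inequality, the time constant
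$$\mu(x)=\lim_{N\to\infty}\frac{h(Nx)}{N}=\inf_{N\geq1}\frac{h(Nx)}{N}$$
exists. It extends to a norm on $\R^d$, whose unit ball is the limit shape \cite{AMP}.

In dimension one the fluctuations are diffusive \cite{CQR}. For $d\geq2$, Can and Nakajima \cite{CN} proved that $\var(\T(x))\leq C|x|/\log|x|$. This has remained the best bound; see the introduction of \cite{CKN}. We replace the logarithm by a power, and we control the mean and the tails on the same scale.

\begin{theo}\label{mt}
Let $d\geq2$. There are positive constants $\e,\alpha$ and $C$, depending only on $d$, such that for all $x\in\Z^d\setminus\{0\}$ and $\lambda\geq0$,
\begin{equation}\label{main1}
\pp\left(|\T(x)-\mu(x)|\geq\lambda|x|^{1/2-\e}\right)\leq Ce^{-\lambda^\alpha}.
\end{equation}
In particular,
\begin{equation}\label{main2}
\var(\T(x))\leq C|x|^{1-2\e}\qquad\text{and}\qquad 0\leq\E\T(x)-\mu(x)\leq C|x|^{1/2-\e}.
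\end{equation}
\end{theo}

The proof is by contradiction and gives no value of $\e$. In particular, we do not reach the order $|x|^{2/3}$ that KPZ scaling predicts for the variance when $d=2$.

The logarithmic gain in \cite{CN} comes from a method that Benjamini, Kalai and Schramm \cite{BKS} introduced for first passage percolation, and that was developed in \cite{BR,DHS}. A power saving was obtained by Basu, Sidoravicius and Sly \cite{BSS} for rotationally invariant models in the plane, and by Armstrong and Bou-Rabee \cite{AB} for such models in all dimensions. These are the works closest to ours. Both use that the limit shape is a Euclidean ball. A companion paper, described in \cite[Section 1]{AB}, treats lattice first passage percolation in directions where the time constant satisfies a nondegenerate $C^{2,\alpha}$ condition. No condition of this kind has been verified for that model or for the frog model. Our main task is therefore to allow corners, flat pieces and any other convex geometry.

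\subsection{Sketch of the proof}
As in \cite{BSS,AB}, we show that an almost diffusive bound on small scales improves itself on a larger scale. From \cite{AB} we take the idea of working with $\T-\mu$ at an exponent just below $1/2$, the use of chaining over endpoints, and the plan of treating the variance, the mean and the tails in turn.

If the theorem fails, there is a large scale $n$ on which $\T-\mu$ has some size $\sigma$, while its size on the scale $n/M$ is at most about $Q=\sigma/\sqrt M$ for each fixed $M$. Let $\ell$ be a supporting functional of the limit shape. We measure displacements in units of the convex cap
$$\{z:|z|\leq n/M,\ \mu(z)-\ell(z)\leq Q\}.$$
By homogeneity alone, this cap shrinks by a factor at least $\sqrt m$ when $M$ is multiplied by $m$. This is our substitute for curvature.

Cut the space between $0$ and a target $y$ into $M$ slabs. Without curvature it may be expensive to reroute an optimal path inside a slab. We instead cut the environment open and insert a thin fresh slab, which gives the path room to move sideways. This can increase $\T-\ell$ only slightly. If $y$ is chosen by Ekeland's variational principle \cite{E}, the mean can decrease only slightly, so the change is small in $L^1$. Two facts follow.
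\begin{itemize}
\item[(O1)] The Efron--Stein sum of $\T(y)$ over the $M$ slabs is at most $C\sigma^2$, with $C$ independent of $M$.
\item[(O2)] Sliding one slab sideways by a small fraction of the cap changes $\T(y)$ by a small fraction of $Q$.
\end{itemize}
Now divide each slab into $m$ thinner ones. By (O1), for some $M$ this hardly increases the Efron--Stein sum, so $\T(y)$ is nearly additive in the thin slabs that form one thick slab. This step is a finite version of Tsirelson's principle that a noise with finite spectral sets is classical \cite{Ts}. By (O2) we may average over slides of the thick slab, a local form of the averaging trick of \cite{BKS}. After averaging, the additive part can be large only if the optimal path often visits rare places, and a count of paths excludes this. Thus $\var(\T(y))=o(\sigma^2)$.

Finally, a convex hull argument in the spirit of Alexander \cite{A} passes from these special targets to a general one. It shows that $\T-\mu$ has size at most $\sigma/2$ on the scale $n$, a contradiction.

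\subsection{First passage percolation on the lattice}
The argument uses only a few basic estimates, which are also known for classical first passage percolation. Give the nearest-neighbor edges of $\Z^d$ i.i.d.\ nonnegative weights $\tau_e$, and define $\T$ and $\mu$ from these weights. Let $p_c(d)$ be the threshold of bond percolation.

\begin{theo}\label{fpp}
Let $d\geq2$. Assume that $\pp(\tau_e=0)<p_c(d)$ and that $\E e^{a\tau_e}<\infty$ for some $a>0$. Then \eqref{main1} and \eqref{main2} hold, with constants depending on $d$ and on the law of $\tau_e$.
\end{theo}

For these weights, this answers a question of Kesten \cite[Remark 1]{Ke93}, which is recorded as open in \cite{AB}.

\subsection{Notation}
\begin{itemize}
\item For $u,v\in\R^d$ we put $\T(u,v)=\T(\lfloor u\rfloor,\lfloor v\rfloor)$, with integer parts taken coordinatewise.
\item $\kL$ is the set of linear functionals $\ell$ on $\R^d$ with $\max\{\ell(z):\mu(z)\leq1\}=1$.
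\item $\|\cdot\|_p$ is the $L^p$-norm of a random variable, $a_+=\max\{a,0\}$, and $\E[X;A]=\E[X\I(A)]$.
\item The positive constants $c$ and $C$ may take different values at different places.
\end{itemize}

\subsection{Organization of this paper}
Section 2 collects the basic estimates, a moment norm, a rough bound on $h-\mu$ and a bound on the maximal weight of paths. Theorem \ref{mt} is proved in Section 3 and Theorem \ref{fpp} in Section 4.

\section{Preliminaries}
\subsection{Deviation estimates on first passage times}
Let $\w_x$ be the sequence of increments of the walk ${\rm S}^x$. Then:
\begin{itemize}
\item[(H0)] the variables $\w=(\w_x)_{x\in\Z^d}$ are i.i.d., and $t(u,v)\in[0,\infty]$ is a measurable function of $(v-u,\w_u,\w_v)$.
\end{itemize}

\begin{lem}\label{basic}
There are $C_1\geq1$ and $\e_1\in(0,1]$ such that, for $z\in\Z^d\setminus\{0\}$ and $s\geq1$, each of the following events has probability at most $C_1e^{-s^{\e_1}}$:
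\begin{itemize}
\item[(H1)] some path from $0$ of weight less than $s$ contains a site $w$ with $|w|>s$;
\item[(H2)] $\T(z)\geq s$, provided that $s\geq C_1|z|$;
\item[(H3)] $\T(z)=t(0,z)\geq s$;
\item[(H4)] $|\T(z)-h(z)|\geq s^{3/5}$, provided that $s\geq|z|$.
\end{itemize}
\end{lem}
\begin{proof}
The first event is empty because $t(u,v)\geq|v-u|$. The bound (H2) is \cite[Proposition 2.4]{K}, and it gives $h(z)\leq C|z|$. By \cite[Lemma 2.4]{CN} we have $\pp(\T(z)=t(0,z)=m)\leq Ce^{-m^c}$, and summing over $m\geq s$ gives (H3).

For (H4) we may assume that $s$ is large. If $|z|\leq\sqrt s$, use (H2). Otherwise use \cite[Theorem 1.4]{K}, quoted in \cite[Lemma 2.2]{CN}: there are $a,b,A>0$ such that
$$\pp\big(|\T(z)-h(z)|\geq\lambda\sqrt{|z|}\big)\leq e^{-b\lambda^a}\qquad\text{if }(2+\log|z|)^A\leq\lambda\leq\sqrt{|z|}.$$
The choice $\lambda=|z|^{1/10}$ gives (H4).
\end{proof}

In the rest of Sections 2 and 3 we use only (H0)--(H4) and the fact that $\mu$ is a norm. By (H1) and (H2),
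$$|z|\leq\mu(z)\leq C_1|z|\quad(z\in\R^d),\qquad \mu(z)\leq h(z)\leq C|z|\quad(z\in\Z^d).$$
By (H1) and the Borel--Cantelli lemma, almost surely only finitely many paths from a given site have weight below a given bound. So every finite infimum of weights of paths from a given site is attained.

Let $\Omega_n$ be the event that the following hold for all $u,v\in\Z^d$ with $|u|,|v|\leq n^2$:
\begin{itemize}
\item[(a)] $\T(u,v)\leq C_1|v-u|+n^{1/4}/2$;
\item[(b)] for all $s\geq0$, each path from $u$ of weight at most $s$ stays within distance $s+n^{1/4}$ of $u$;
\item[(c)] if $\T(u,v)=t(u,v)$, then $\T(u,v)\leq n^{1/4}$;
\item[(d)] $|\T(u,v)-h(v-u)|\leq(n+|v-u|)^{3/5}$.
\end{itemize}
A union bound gives $\e_2\in(0,\e_1]$ with $\pp(\Omega_n^c)\leq Ce^{-n^{\e_2}}$. On $\Omega_n$, an optimal path from $0$ to a site at distance $O(n)$ stays within distance $O(n)$ of $0$. Each of its steps has weight at most $n^{1/4}$ and length at most $2n^{1/4}$.

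\subsection{A moment norm}
Put $\beta=2/\e_2$ and
$$\|X\|_*=\sup_{p\in\{1,2,\ldots\}}p^{-\beta}\|X\|_p.$$
If $|z|\leq An$ and $B$ is any event with $\pp(B)\leq2\pp(\Omega_n^c)$, then
\begin{equation}\label{bad}
\|(\T(z)+n)\I(B)\|_*\leq C(A).
\end{equation}
This follows from the Cauchy--Schwarz inequality, since $\|\T(z)+n\|_{2p}\leq Cnp^{1/\e_2}$ by (H2) and $\pp(B)^{1/(2p)}\leq Ce^{-n^{\e_2}/(2p)}\leq Cp^{1/\e_2}/n$.

\begin{lem}\label{norm}
Let $(X_j)$ be countably many random variables with $\|X_j\|_*\leq1$.
\begin{itemize}
\item[(i)] Let $q\geq1$ be an integer, $\theta>0$, $c_j\geq0$ and $B=1+\sum_j(1+c_j)^{-q}$. Then
$$\big\|\sup_j(X_j-c_j)_+\big\|_*\leq C(q,\theta)B^\theta.$$
In particular, $\|\max_{j\leq N}|X_j|\|_*\leq C(\theta)N^\theta$.
\item[(ii)] If $X_1,\ldots,X_M$ are independent, then $\|\sum_{j\leq M}X_j\|_p\leq3p^\beta$ for all integers $p\geq p_1(M)$.
\end{itemize}
\end{lem}
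\begin{proof}
(i) We have $(X_j-c_j)_+^p\leq(1+|X_j|)^{p+q}(1+c_j)^{-q}$. So the $p$-th moment of the supremum is at most $B(2(p+q)^\beta)^{p+q}\leq B(Cp^\beta)^p$. This suffices for $p\geq1/\theta$, and smaller $p$ follow by monotonicity of the $L^p$-norms.

(ii) Using $p!\leq p^p$, $k!\geq(k/e)^k$ and $\beta\geq1$, we get
$$\E\Big|\sum_jX_j\Big|^p\leq\sum_{k_1+\dots+k_M=p}p!\prod_j\frac{k_j^{\beta k_j}}{k_j!}\leq(p+1)^Me^pp^{\beta p}.\qedhere$$
\end{proof}

\subsection{A rough bound on the non-random fluctuation}
The two arguments here follow ideas of Alexander \cite{A} and Tessera \cite{Te}.

\begin{lem}\label{hull}
Let $\kappa\in[0,1/2]$, and let $G$ be a set of sites $y$ with $0<|y|\leq R$. Suppose that for each $\ell\in\kL$ some $y\in G$ has $\ell(y)\geq(1-\kappa)\mu(y)$. Then each $x\in\Z^d$ can be written as $x=y_1+\dots+y_N+z$, where $N\geq0$, $y_j\in G$, $|z|\leq(d+1)R$ and
$$\mu(y_1)+\dots+\mu(y_N)+\mu(z)\leq(1+2\kappa)\mu(x).$$
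\end{lem}
\begin{proof}
By the separation theorem, the convex hull of $\{y/\mu(y):y\in G\}$ contains $\{\mu\leq1-\kappa\}$. By Carath\'eodory's theorem, $x=\sum_{i=0}^d\alpha_iy'_i$ with $y_i'\in G$, $\alpha_i\geq0$ and $\sum_i\alpha_i\mu(y'_i)=\mu(x)/(1-\kappa)$. Take $\lfloor\alpha_i\rfloor$ copies of each $y_i'$, and let $z$ be the remainder.
\end{proof}

\begin{lem}\label{rough}
For all $x\in\Z^d$ we have $h(x)-\mu(x)\leq C|x|^{3/4}$ and $\|\T(x)-\mu(x)\|_*\leq C|x|^{3/4}$.
\end{lem}
\begin{proof}
Fix $\ell\in\kL$ and let $g(R)=\max\{\ell(y):y\in\Z^d,\ h(y)\leq R\}$. The definition of $\mu$ gives $\liminf_{R\to\infty}g(R)/R\geq1$.

Let $R$ be large and $h(y)\leq2R$. Take a configuration in $\Omega_{\lceil R\rceil}$, and let $w$ be the last site of an optimal path from $0$ to $y$ with $\T(w)\leq\T(y)/2$. By (c) and (d), both $h(w)$ and $h(y-w)$ are at most $R+C_2R^{3/5}$ for a constant $C_2$. Hence $g(2R)\leq2g(R+C_2R^{3/5})$.

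Set $R_0=R$ and $R_{k+1}=2(R_k-C_2R_k^{3/5})$. Then $g(R_{k+1})\leq2g(R_k)$ and $R_k\geq(3/2)^kR$, so
$$g(R)\geq\liminf_{k\to\infty}2^{-k}g(R_k)\geq R\prod_{k\geq0}(1-C_2R_k^{-2/5})\geq(1-\kappa)R,\qquad\kappa=CR^{-2/5}.$$
Thus for each $\ell$ there is $y$ with $(1-\kappa)R\leq\ell(y)\leq\mu(y)\leq h(y)\leq R$. Lemma \ref{hull} and the subadditivity of $h$ give $h(x)\leq(1+2\kappa)^2\mu(x)+CR$. For large $|x|$, the choice $R=|x|^{3/4}$ proves the first claim. The second follows from the first, (d) and \eqref{bad}, with $n=|x|$.
\end{proof}

\subsection{The maximal weight of directed paths}
For $\mathbf a=(a_1,\ldots,a_M)\in(\Z^d)^M$, put $a_0=0$ and
$${\rm len}(\mathbf a)=M+\sum_{i=1}^M|a_i-a_{i-1}|.$$
The next lemma is a variant of the greedy lattice animal bound \cite{CGGK}; a similar statement appears in \cite[Section 2]{AB}. Variables with the same index $i$ may depend on each other in any way.

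\begin{lem}\label{animal}
\begin{itemize}
\item[(i)] Let $\xi_i(a)$, for $1\leq i\leq M$ and $a\in\Z^d$, be Bernoulli variables such that $\E\prod_{i\in I}\xi_i(a_i)\leq q^{|I|}$ for all $I$ and $\mathbf a$. There is a random variable $\kR\geq0$ with $\E\kR\leq Cq^{1/(d+1)}M$ such that, for all $\mathbf a$,
$$\sum_i\xi_i(a_i)\leq Cq^{1/(d+1)}{\rm len}(\mathbf a)+\kR.$$
\item[(ii)] Let $Y_i(a)\geq0$ and $\|Y_i(a)\|_{2d+2}\leq1$. Assume that the families $Y_i(\cdot)$ with $i$ in any one residue class modulo $m_0$ are independent. There is $\kR\geq0$ with $\E\kR\leq Cm_0M$ such that $\sum_iY_i(a_i)\leq Cm_0\,{\rm len}(\mathbf a)+\kR$ for all $\mathbf a$.
\end{itemize}
\end{lem}
\begin{proof}
(i) Let $\lambda=C_0q^{1/(d+1)}$ with $C_0$ large. We may assume that $0<\lambda<1$. Put $\kR=\sup_{\mathbf a}(\sum_i\xi_i(a_i)-\lambda\,{\rm len}(\mathbf a))_+$. If $\xi_i(a_i)=1$ exactly for the indices $i_1<\dots<i_k$, then, with $i_0=0$,
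$$k-\lambda\,{\rm len}(\mathbf a)\leq e^{k-\lambda\,{\rm len}(\mathbf a)}\leq\prod_{j=1}^k\xi_{i_j}(a_{i_j})\,e^{1-\lambda(i_j-i_{j-1})-\lambda|a_{i_j}-a_{i_{j-1}}|}.$$
So $\kR$ is at most the sum of these products over all $k\geq1$, all $i_1<\dots<i_k$ and all $a_{i_1},\ldots,a_{i_k}$. There are at most $M$ choices of $i_1$, and hence
$$\E\kR\leq\sum_{k\geq1}(eq)^kM(C/\lambda)^{(d+1)k-1}\leq\lambda M.$$

(ii) We have $Y\leq1+\sum_{k\geq0}2^k\I(Y>2^k)$. In each residue class, apply (i) to $\I(Y_i(a)>2^k)$ with $q^{1/(d+1)}=4^{-k}$, and sum over $k$.
\end{proof}

\section{Proof of Theorem \ref{mt}}
\subsection{An extremal scale}
By Markov's inequality, it is enough to find $\chi<1/2$ such that
\begin{equation}\label{goal}
\sup_{x\neq0}|x|^{-\chi}\|\T(x)-\mu(x)\|_*<\infty.
\end{equation}
Assume throughout this section that there is no such $\chi$. For an integer $\nu\geq10$, let $\chi=1/2-1/\nu$. For $\kappa>0$, Lemma \ref{rough} shows that the ratio
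$$\frac{\|\T(x)-\mu(x)\|_*}{|x|^\chi+\kappa|x|^{4/5}}$$
attains its maximum at some $x_*\neq0$. Choose $\kappa$ so small that this maximum is at least $\nu$, and put
$$n=|x_*|,\qquad Z=\T(x_*)-\mu(x_*),\qquad\sigma=\|Z\|_*.$$
Then
\begin{equation}\label{sigma}
\nu n^{\chi}\leq\sigma\leq Cn^{3/4},
\end{equation}
and by maximality, for all $z\in\Z^d$,
\begin{equation}\label{scale}
\|\T(z)-\mu(z)\|_*\leq\sigma\max\big\{(|z|/n)^\chi,(|z|/n)^{4/5}\big\}.
\end{equation}

We let $\nu\to\infty$, so that $n\to\infty$ by \eqref{sigma}. All the parameters introduced below ($\Lambda,M,\eta$ and so on) are fixed before this limit is taken. Every statement is meant for $\nu$ large in terms of these parameters, uniformly in the functional $\ell$ and the target $y$. The same convention applies to $o(\cdot)$. For example, we may use $M^{-\chi}\leq2M^{-1/2}$.

\subsection{Stable targets and the proof of Theorem \ref{mt}}
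For $\ell\in\kL$, define
$$\bT(u,v)=\T(u,v)-\ell(v-u),\qquad\bar h=h-\ell,\qquad {\rm e}=\mu-\ell,$$
and $\varphi(z)={\rm e}(z)+\sigma(|z|/n)^{1/2}$. Then $\bT$ obeys the triangle inequality and is additive along optimal paths. The function ${\rm e}$ is nonnegative, subadditive and positively homogeneous, ${\rm e}\leq\bar h$ on $\Z^d$, and $\varphi$ is subadditive.

Let $\Lambda\geq1$. A site $y$ is \emph{$\Lambda$-admissible} for $\ell$ if $n/\Lambda\leq|y|\leq\Lambda n$ and $\bar h(y)\leq\Lambda\sigma$. In this case $\|\bT(0,y)\|_*\leq2\Lambda\sigma$ by \eqref{scale}. The site is \emph{$\Lambda$-stable} if, in addition,
\begin{equation}\label{stable}
\bar h(y+z)\geq\bar h(y)-\Lambda\varphi(z)\qquad\text{for all }z\in\Z^d.
\end{equation}

\begin{prop}\label{pvar}
For each fixed $\Lambda$, we have $\var(\T(y))=o(\sigma^2)$, uniformly over $\ell\in\kL$ and $\Lambda$-stable $y$.
\end{prop}

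This is the main estimate. We use it to prove the first part of the next proposition.

\begin{prop}\label{pZ}
\begin{itemize}
\item[(i)] $\|Z\|_1=o(\sigma)$.
\item[(ii)] There is $p_1$, independent of $\nu$, such that $\|Z\|_p\leq\sigma p^\beta/2$ for all integers $p\geq p_1$.
\end{itemize}
\end{prop}

\begin{proof}[Proof of Theorem \ref{mt} assuming Proposition \ref{pZ}]
For each $p<p_1$, the Cauchy--Schwarz inequality and (i) give $\E|Z|^p\leq(\E|Z|)^{1/2}(\E|Z|^{2p-1})^{1/2}=o(\sigma^p)$. Together with (ii), this yields $\|Z\|_*\leq\sigma/2$ for large $\nu$. This contradicts the definition of $\sigma$, so \eqref{goal} holds for some $\chi<1/2$.
\end{proof}

\subsection{Caps and slabs}\label{sec:caps}
Fix $\ell\in\kL$. Let $\pi$ be the functional obtained by rounding each coefficient of $\ell$ to a nearest integer. Its coefficients are bounded uniformly in $\ell$. Since $|z|\leq\mu(z)\leq{\rm e}(z)+\pi(z)+|z|/2$,
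\begin{equation}\label{pi}
|z|\leq2\pi(z)+2{\rm e}(z).
\end{equation}

\subsubsection{Caps}
For an integer $M\geq2$, put
$$r=n/M,\qquad Q=\sigma/\sqrt M,\qquad\kC=\{z\in\R^d:|z|\leq r,\ {\rm e}(z)\leq Q\}.$$
By \eqref{sigma}, $n^{1/4}=o(Q)$ and $Q=o(r)$. The set $\kC$ is a convex body. By John's theorem \cite{J}, it contains an ellipsoid whose dilation by the factor $d$ about its center contains $\kC$. Hence there are $b\in\R^d$ and a parallelotope $E=\{\sum_js_jg_j:|s_j|\leq1\}$ such that
\begin{equation}\label{john}
b+E\subset\kC\subset b+d^{3/2}E.
\end{equation}
Let $\tn{\cdot}=\tn{\cdot}_M$ be the norm with unit ball $E$. Since $0\in\kC$, we have $\tn b\leq d^{3/2}$ and $\kC\subset2d^{3/2}E$. Also $E\subset(\kC-\kC)/2$. By homogeneity,
\begin{equation}\label{cap}
\frac{|z|}r\leq\tn z\leq C\Big(\frac{|z|}r+\frac{{\rm e}(z)}Q\Big)\leq\frac{C|z|}Q.
\end{equation}
The cap for $mM$ is contained in $m^{-1/2}\kC$, so
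\begin{equation}\label{two}
\tn z_M\leq Cm^{-1/2}\tn z_{mM}.
\end{equation}
We also note that
\begin{equation}\label{forward}
\pi>0\quad\text{on }b+E/5.
\end{equation}
Indeed, let $P=\max_E\pi$. By \eqref{pi}, $\pi\geq-Q$ on $\kC$, so $\pi(b)\geq P-Q$. The cap contains a point with ${\rm e}(z)=0$ and $|z|=r$, so $P\geq cr$ by \eqref{pi} again. Thus $\pi\geq4P/5-Q>0$ on $b+E/5$.

For $\eta\in(0,1]$, let $\Gamma_\eta$ be the lattice generated by $2\eta g_1,\ldots,2\eta g_d$. The translates of $\eta E$ by $\Gamma_\eta$ cover $\R^d$. So for each $u\in\R^d$ we can choose $u^-,u^+\in\Gamma_\eta$ with
$$u-u^-\in\eta(b+E),\qquad u^+-u\in\eta(b+E).$$

\begin{lem}\label{chain}
Fix $M$ and $\eta$. There are variables $\Xi(a)\geq0$, $a\in\Gamma_\eta$, such that $\Xi(a)$ depends only on $\w$ within distance $Cr$ of $a$ and $\|\Xi(a)\|_*\leq C\eta^{2/5}Q$. Moreover, on $\Omega_n$, for all $|u|\leq2n^{3/2}$,
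$$\bT(u^-,u)\leq\Xi(u^-),\qquad\bT(u,u^+)\leq\Xi(u^+).$$
The constant $C$ does not depend on $M$ or $\eta$.
\end{lem}

\begin{lem}\label{compare}
Fix $A\geq1$, $M$ and $0<\eta\leq s\leq1$. There are variables $Y(x)\geq s^{2/5}Q$, $x\in\R^d$, such that $Y(x)$ depends only on $\w$ within distance $Cr$ of $x$,
$$\|Y(x)\|_*\leq Cs^{2/5}\eta^{-1/100}Q,$$
and the following holds on $\Omega_n$. If $|x|\leq n^{3/2}$, $|u-x|\leq Ar$, $|v-x|\leq Ar$, $|v-u|\leq Asr$ and $z\in10\eta b+2\eta E$, then
$$\bT(u,v+z)-\kE\leq{\rm e}(v-u+4\eta b)\leq\bT(u,v)+\kE,$$
where $\kE=Y(x)+s^{2/5}Q(\tn{u-x}+\tn{v-x})^{1/6}$. The constant $C$ depends on $A$, but not on $M$, $\eta$ or $s$.
\end{lem}

The middle term does not involve the environment. This will let us use the two inequalities in two different environments.

\subsubsection{Slabs}
Let $y$ be $\Lambda$-admissible. Until the end of Section \ref{sec:var}, constants may depend on $\Lambda$ but on no other parameter. By \eqref{pi} and \eqref{sigma}, $cn\leq\pi(y)\leq Cn$. Put $\pi_i=i\pi(y)/M$ and
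$$H_0=\Z^d,\qquad H_i=\{x\in\Z^d:\pi(x)\geq\pi_i\}\quad(0<i<M),\qquad H_M=\varnothing.$$
The \emph{slabs} $\Sigma_i=H_{i-1}\setminus H_i$, $1\leq i\leq M$, form a partition of $\Z^d$.

Let $\gamma$ be an optimal path from $0$ to $y$, chosen by a fixed rule, and suppose that $\Omega_n$ occurs. If $u$ comes before $v$ on $\gamma$, then (d) and Lemma \ref{rough} give
$${\rm e}(u)+{\rm e}(v-u)+{\rm e}(y-v)\leq\bT(0,y)+Cn^{3/4}\leq Cn^{3/4}.$$
Hence, by \eqref{pi},
\begin{equation}\label{directed}
|v-u|\leq2\pi(v-u)+Cn^{3/4}.
\end{equation}

For $0<i<M$, let $u_i$ be the site of $\gamma$ just before its first site in $H_i$, and let $v_i$ be the site just after its last site outside $H_i$. Put $u_0=v_0=0$ and $u_M=v_M=y$. Both $\pi(u_i)$ and $\pi(v_i)$ equal $\pi_i+O(n^{1/4})$. So \eqref{directed} shows that these sites come in the order $u_0,v_0,u_1,v_1,\ldots$ along $\gamma$, and that $|v_i-u_i|=o(n)$.

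Let $\gamma_i$ be the part of $\gamma$ from $u_{i-1}$ to $u_i$, and set
$$\rho_i=\max_{w\in\gamma_i}\tn{w-u_{i-1}}\quad(1\leq i\leq M),\qquad\rho_{M+1}=0.$$
Choose $a_i\in\Gamma_1$ with $\tn{a_i-u_{i-1}}\leq1$; thus $a_1=0$. All sites of $\gamma$ in $\Sigma_i$ lie between $u_{i-1}$ and $v_i$ along $\gamma$. Every site $w$ of $\gamma$ between these two satisfies
\begin{equation}\label{near}
|w-a_i|\leq Ar,\qquad\tn{w-u_{i-1}}\leq\rho_i+\rho_{i+1},
\end{equation}
with $A=A(\Lambda)$. The first bound follows by adding \eqref{directed} for the pairs $(u_{i-1},w)$ and $(w,v_i)$. We always apply Lemma \ref{compare} with this $A$.

Let $\w^1,\ldots,\w^M$ be auxiliary random elements, independent of each other and of $\w$. We call a family $(Y_i(a))_{i\leq M,\,a\in\Gamma_1}$ \emph{local} if each $Y_i(a)$ is a function of $\w^i$ and of $\w$ within distance $Cr$ of $a$.

\begin{lem}\label{skeleton}
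Let $y$ be $\Lambda$-admissible.
\begin{itemize}
\item[(i)] On $\Omega_n$ we have $cQ\rho_i\leq\bT(u_{i-1},u_i)+CY(a_i)$, where $Y$ is given by Lemma \ref{compare} with $\eta=s=1$.
\item[(ii)] $\E[\sum_i\rho_i;\Omega_n]\leq CM$.
\item[(iii)] If $(Y_i(a))$ is local and $\|Y_i(a)\|_*\leq1$, then $\E[\sum_i|Y_i(a_i)|^q;\Omega_n]\leq CM$ for $1\leq q\leq6$.
\end{itemize}
\end{lem}

Lemmas \ref{chain}, \ref{compare} and \ref{skeleton} are proved in Section \ref{sec:lems}.

\subsection{Proof of Proposition \ref{pvar}}\label{sec:var}
Let $y$ be $\Lambda$-stable and put $X=\bT(0,y)$.

\subsubsection{Inserting and resampling slabs}
Let $\eta\in(0,1/2]$, and let $z,z'$ be sites in $10\eta b+2\eta E$. Such sites exist by \eqref{cap}, because $Q\to\infty$. By \eqref{forward}, the sets $\Z^d\setminus H_{i-1}$, $\Sigma_i+z$ and $H_i+z+z'$ are disjoint. Define an environment $\tilde\w$ by
$$\tilde\w_x=\w_x\ \ (x\notin H_{i-1}),\qquad\tilde\w_{x+z}=\w_x\ \ (x\in\Sigma_i),\qquad\tilde\w_{x+z+z'}=\w_x\ \ (x\in H_i),$$
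and by $\tilde\w_x=\w^i_x$ at all other sites, where $\w^i$ is an independent copy of $\w$. Then $\tilde\w$ has the same law as $\w$. We write $X[i,z,z']$ for the value of $\bT(0,y+z+z')$ in $\tilde\w$.

\begin{lem}\label{insert}
We have $\sum_{i=1}^M\E|X[i,z,z']-X|\leq C\eta^{1/3}MQ$.
\end{lem}
\begin{proof}
Suppose that $\w$ and $\tilde\w$ both belong to $\Omega_n$. Consider the parts of $\gamma$ from $0$ to $u_{i-1}$, from $v_{i-1}$ to $u_i$, and from $v_i$ to $y$. Translate them by $0$, $z$ and $z+z'$, respectively. By (H0), the translates have the same weights in $\tilde\w$ as the original parts have in $\w$. Joining them gives
\begin{align*}
X[i,z,z']-X\leq{}&\bT(u_{i-1},v_{i-1}+z)(\tilde\w)-\bT(u_{i-1},v_{i-1})(\w)\\
&+\bT(u_i+z,v_i+z+z')(\tilde\w)-\bT(u_i,v_i)(\w).
\end{align*}
Since $|v_j-u_j|=o(n)$, Lemma \ref{compare} applies with $s=\eta$. We use its first inequality in $\tilde\w$ and its second in $\w$. By \eqref{near}, the right side above is at most
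$$2Y(a_i)(\w)+Y(a_i)(\tilde\w)+Y(a_i+z)(\tilde\w)+C\eta^{2/5}Q(1+\rho_i+\rho_{i+1})^{1/6}.$$
As $|z|,|z'|\leq10r$, the first three terms are the values at $a_i$ of local families with norm at most $C\eta^{1/3}Q$. We apply Lemma \ref{skeleton}, and use \eqref{bad} when $\w$ or $\tilde\w$ is outside $\Omega_n$. This yields
$$\sum_i\E(X[i,z,z']-X)_+\leq C\eta^{1/3}MQ.$$
On the other hand, $z+z'\in20\eta\,\kC$. So \eqref{stable} gives
$$\E(X[i,z,z']-X)=\bar h(y+z+z')-\bar h(y)\geq-\Lambda\varphi(z+z')\geq-C\eta^{1/2}Q.$$
We conclude with the identity $|x|=2x_+-x$ for real $x$.
\end{proof}

Let $\E_i$ denote integration over the variables in $\Sigma_i$, and put $D_i=X-\E_iX$.

\begin{lem}\label{fourth}
We have $\sum_{i=1}^M\E D_i^4\leq CMQ^4$.
\end{lem}
\begin{proof}
Let $X^{(i)}$ be the value of $X$ after $\Sigma_i$ is resampled. Take $\eta$ and $z$ as above. Let $\hat\w$ be obtained by first resampling $\Sigma_i$ and then performing the insertion with $z'=z$. Let $\hat X_i$ be the value of $\bT(0,y+2z)$ in $\hat\w$. Then $\hat X_i-X^{(i)}$ has the law of $X[i,z,z]-X$.

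If $\w,\hat\w\in\Omega_n$, we keep the parts of $\gamma$ before $u_{i-1}$ and after $v_i$, and obtain
\begin{align*}
\hat X_i-X&\leq\bT(u_{i-1},v_i+2z)(\hat\w)-\bT(u_{i-1},v_i)(\w)\\
&\leq Y(a_i)(\w)+Y(a_i)(\hat\w)+CQ(1+\rho_i+\rho_{i+1})^{1/6}.
\end{align*}
Here Lemma \ref{compare} is used with $s=1$ and with $2\eta$ in place of $\eta$. By Lemma \ref{skeleton} and \eqref{bad},
$$\sum_i\E(\hat X_i-X)_+^6\leq C\eta^{-6/100}MQ^6.$$
Combining this with Lemma \ref{insert}, we get
$$\frac1M\sum_i\pp\big(X^{(i)}-X>2\lambda Q\big)\leq C\eta^{1/3}\lambda^{-1}+C\eta^{-6/100}\lambda^{-6}.$$
For each of the finitely many powers of two $\lambda\in[1,M]$, choose $\eta=\lambda^{-12}/2$. The right side is then at most $C\lambda^{-5}$. For $\lambda\geq M$, the bound $\|X\|_{10}\leq C\sqrt MQ$ shows that the left side is at most $C(\sqrt M/\lambda)^{10}\leq C\lambda^{-5}$. Since $X^{(i)}-X$ is symmetric, it follows that $\sum_i\E(X^{(i)}-X)^4\leq CMQ^4$. Jensen's inequality completes the proof.
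\end{proof}

\subsubsection{Choice of two scales}
Fix an integer $L\geq2$. We will show that $\var(X)\leq C\sigma^2L^{-2}$ for large $\nu$, which proves the proposition. Put
$$K=L^{4d+8},\qquad\eta=L^{-9}.$$
Fix an integer $m\geq2$ with $2Cm^{-1/2}KL^4\leq\eta$, where $C$ is the constant in \eqref{two}.

Let $\kN(M)=\sum_{i=1}^M\E D_i^2$ be the Efron--Stein sum for the partition into $M$ slabs. By Lemma \ref{fourth}, $\kN(M)\leq CMQ^2=C\sigma^2$ for each fixed $M$, and $C$ does not depend on $M$. Hence some $M\in\{m,m^2,\ldots,m^{L^2}\}$ satisfies
\begin{equation}\label{pigeon}
\kN(mM)-\kN(M)\leq C\sigma^2L^{-2}.
\end{equation}
This $M$ depends on $\nu$, $\ell$ and $y$, but it ranges over a fixed finite set.

Put $M'=mM$ and $Q'=\sigma/\sqrt{M'}$. We call the $M$ thick slabs \emph{windows} and index them by $I$. Each window is a union of $m$ thin slabs. For the rest of this proof, $\Sigma_i,\E_i,D_i,u_i$ and $\rho_i$ refer to the $M'$ thin slabs. If $\Sigma_i$ lies in the window $I$, let $\kF_i$ be generated by the variables in the windows before $I$, and let $\kG_i$ be generated by $\kF_i$ and the variables in $\Sigma_i$. The operators
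$$\Pi_i=\E[\,\cdot\mid\kG_i]-\E[\,\cdot\mid\kF_i]$$
are mutually orthogonal projections in $L^2$.

Let $X=\sum_{S\subset\{1,\ldots,M'\}}X_S$ be the orthogonal Efron--Stein decomposition, where $X_S=\prod_{i\in S}(1-\E_i)\prod_{i\notin S}\E_i\,X$. If $k(S)$ is the number of windows met by $S$, then
$$\kN(M')-\kN(M)=\sum_S(|S|-k(S))\|X_S\|_2^2.$$
So the sets with two elements in one window contribute at most $C\sigma^2L^{-2}$ to $\var(X)$, by \eqref{pigeon}. For any other nonempty $S$, we have $\Pi_iX_S=X_S$ with $i=\max S$. Therefore
\begin{equation}\label{level1}
\var(X)\leq C\sigma^2L^{-2}+\sum_i\|\Pi_iX\|_2^2.
\end{equation}

\subsubsection{Averaging over slides of a window}
Since $d\geq2$, the kernel of $\pi$ contains a nonzero site of bounded length. By \eqref{cap}, some integer multiple $w$ of it has $L^4\leq\tn w_{M'}\leq2L^4$. By the choice of $m$, $\tn{Kw}_M\leq\eta$.

For a window $I$ and $k\in\Z$, define $(\theta_{I,k}\w)_x=\w_{x-kw}$ for $x$ in $I$, and $(\theta_{I,k}\w)_x=\w_x$ otherwise. This map preserves the law of $\w$ and acts separately on each thin slab.

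Choose a site $z\in10\eta b+\eta E$, where $b$ and $E$ belong to the scale $M$. For $1\leq k\leq K$, the insertions at the window $I$ satisfy
$$X[I,z+kw,z-kw]=X[I,z,z]\circ\theta_{I,k},$$
because both sides are computed in the same environment. So the difference $\Delta_{I,k}=X-X\circ\theta_{I,k}$ satisfies $\sum_I\E|\Delta_{I,k}|\leq C\eta^{1/3}MQ$, by Lemma \ref{insert}. Moreover, $X$ and $X\circ\theta_{I,k}$ have the same integral over the window $I$, so $\sum_I\E\Delta_{I,k}^4\leq CMQ^4$ by Lemma \ref{fourth}. H\"older's inequality gives
\begin{equation}\label{slide}
\sum_I\E\Delta_{I,k}^2\leq C(\eta^{1/3}MQ)^{2/3}(MQ^4)^{1/3}=C\sigma^2L^{-2}.
\end{equation}

When $i$ is given, we write $\theta_k=\theta_{I,k}$ for the window $I$ containing $\Sigma_i$, and we set ${\rm Av}_iF=K^{-1}\sum_{k=1}^KF\circ\theta_k$. The variable ${\rm Av}_i\E_iX$ does not depend on the variables in $\Sigma_i$, so $\Pi_i$ annihilates it. Hence \eqref{level1}, \eqref{slide} and the orthogonality of the $\Pi_i$ imply
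\begin{equation}\label{averaged}
\var(X)\leq C\sigma^2L^{-2}+2\sum_i\|\Pi_i{\rm Av}_iD_i\|_2^2.
\end{equation}

\subsubsection{Localization}
By the Hahn--Banach theorem, there is a linear functional $f$ with $f(w)=1$ and $|f|\leq L^{-4}\tn{\cdot}_{M'}$. Divide $\Sigma_i$ into the strips
$$B_{i,j}=\{x\in\Sigma_i:j\leq f(x)<j+1\},\qquad j\in\Z.$$
Then $B_{i,j}+w=B_{i,j+1}$. Let $X_{i,j}+\ell(y)$ be the infimum of the weights of those paths from $0$ to $y$ whose sites in $\Sigma_i$ all lie in $B_{i,j}\cup B_{i,j+1}$; it may be infinite. Define
$$U_i=\max\Big\{-LQ',\ \min\big\{LQ',\ \inf_jX_{i,j}-\E_iX\big\}\Big\}.$$

On $\Omega_n$, put $j_i=\lfloor f(u_{i-1})-1/2\rfloor$. Let $G_i=\Omega_n\cap\{\rho_i+\rho_{i+1}\leq L^4/2\}$. By \eqref{near}, $X_{i,j_i}=X$ on $G_i$. Choose measurably an index $J_i$ attaining $\inf_jX_{i,j}$, with $J_i=j_i$ on $G_i$. The definition of $U_i$ and (H0) give the following property:
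\begin{equation}\label{pivotal}
\begin{gathered}
\text{a change of $\w$ in $B_{i,j}$ increases $U_i$ by at most $2LQ'$,}\\
\text{and does not increase it unless $j\in\{J_i,J_i+1\}$.}
\end{gathered}
\end{equation}

We have $U_i=D_i$ outside the event $G_i^c\cup\{|D_i|>LQ'\}$. By Lemma \ref{skeleton} (ii) and Lemma \ref{fourth},
\begin{equation}\label{rare}
\sum_i\pp\big(G_i^c\cup\{|D_i|>LQ'\}\big)\leq CM'L^{-4}.
\end{equation}
Using $|D_i-U_i|\leq|D_i|+LQ'$, the Cauchy--Schwarz inequality and Lemma \ref{fourth} again, we obtain
\begin{equation}\label{clip}
\sum_i\|D_i-U_i\|_2^2\leq CM'Q'^2L^{-2}=C\sigma^2L^{-2}.
\end{equation}

Recall the Efron--Stein inequality \cite[Theorem 3.1]{BLM}: a square integrable function $F$ of independent variables satisfies $\var(F)\leq\sum_j\E(F^{(j)}-F)_+^2$, where $F^{(j)}$ is obtained by resampling the $j$-th variable. It extends to countably many variables by martingale convergence. We apply it, conditionally on $\kF_i$, to $\E[{\rm Av}_iU_i\mid\kG_i]$ as a function of the strips of $\Sigma_i$. By \eqref{pivotal},
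\begin{equation}\label{es}
\|\Pi_i{\rm Av}_iU_i\|_2^2\leq4L^2Q'^2\,\E\sum_jp_i(j)^2,
\end{equation}
where
$$p_i(j)=\frac1K\sum_{k=1}^K\pp\big(j+k-J_i\circ\theta_k\in\{0,1\}\mid\kG_i\big).$$
Clearly $p_i(j)\leq1$ and $\sum_jp_i(j)=2$. Since $\theta_k$ preserves the conditional law given $\kF_i$,
\begin{equation}\label{spread}
\E[p_i(j)\mid\kF_i]=\frac1K\sum_{k=1}^K\pp\big(j+k-J_i\in\{0,1\}\mid\kF_i\big)\leq\frac2K.
\end{equation}

\subsubsection{Strips with large $p_i(j)$ are seldom used}
Define
$$\xi_i^k(j)=\I\big(\max\{p_i(j-k),p_i(j+1-k)\}>L^{-4}\big)\circ\theta_{-k}.$$
We use that $p_i(j)$ is $\kG_i$-measurable, and then change variables by $\theta_k$. This gives
\begin{align}
\E\sum_jp_i(j)^2&\leq2L^{-4}+\E\sum_jp_i(j)\I\big(p_i(j)>L^{-4}\big)\notag\\
&\leq2L^{-4}+\frac2K\sum_{k=1}^K\E\,\xi_i^k(J_i).\label{popular}
\end{align}

Fix $k$. The variable $\xi_i^k(j)$ is $\kG_i$-measurable. So it is determined by the first $i$ thin slabs, and its conditional mean given the first $i-1$ thin slabs equals its conditional mean given $\kF_i$. By \eqref{spread} and Markov's inequality, this mean is at most $q=4L^4/K=4L^{-4(d+1)}$. Successive conditioning shows that Lemma \ref{animal} (i) applies, with $\Z$ viewed as a coordinate axis of $\Z^d$.

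On $\Omega_n$, the sequence $(j_i)$ has ${\rm len}\leq C(M'+\sum_i\rho_i)$. Hence, by \eqref{rare} and Lemma \ref{skeleton} (ii),
$$\sum_i\E\,\xi_i^k(J_i)\leq\sum_i\pp(G_i^c)+\E\Big[\sum_i\xi_i^k(j_i);\Omega_n\Big]\leq CM'L^{-4}.$$
Now \eqref{es} and \eqref{popular} give $\sum_i\|\Pi_i{\rm Av}_iU_i\|_2^2\leq C\sigma^2L^{-2}$. Since $\Pi_i{\rm Av}_i$ is a contraction in $L^2$, we conclude from \eqref{averaged} and \eqref{clip} that $\var(X)\leq C\sigma^2L^{-2}$. This proves Proposition \ref{pvar}. \qed

\subsection{Proof of Proposition \ref{pZ}}
\subsubsection{Proof of Proposition \ref{pZ} (i)}
We first find a good increment for each supporting functional.

\begin{lem}\label{good}
There is $c_0\in(0,1)$ with the following property. Fix $\tau,\delta\in(0,1)$. For large $\nu$ and every $\ell\in\kL$, there is a site $y$ with $c_0\tau n\leq|y|\leq4\tau n$ and $\E|\bT(0,y)|\leq\delta\sigma$.
\end{lem}
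\begin{proof}
Fix $M$ with $4M^{4/5}\leq\delta M/20$. By \eqref{pi}, there is $x^0\in\R^d$ with ${\rm e}(x^0)=0$, $\pi(x^0)=M\tau n$ and $|x^0|\leq2M\tau n$. For $y^0=\lfloor x^0\rfloor$, the bound \eqref{scale} gives $\E|\bT(0,y^0)|\leq4M^{4/5}\sigma$. In particular, $y^0$ is admissible, with a parameter depending only on $M$ and $\tau$.

We use the construction of Section \ref{sec:caps} for $y^0$ with $M$ slabs. Choose $R\geq1$ large and then $\eta$ small, both independent of $\nu$ and $\ell$. Then each of the following events has probability at most $1/5$:
$$\{\bT(0,y^0)>M\delta\sigma/4\},\qquad\Omega_n\cap\Big\{\sum_i\rho_i>R\Big\},\qquad\Big\{\max_{a\in\Gamma}\Xi(a)>\delta\sigma/8\Big\}.$$
Here $\Gamma=\{a\in\Gamma_\eta:\tn a\leq R+2d^{3/2}\}$. For the second event we used Lemma \ref{skeleton} (ii). For the third, $\Gamma$ has at most $C(R/\eta)^d$ points, so the maximum has mean at most $C(R/\eta)^{1/5}\eta^{2/5}\sigma$ by Lemmas \ref{norm} (i) and \ref{chain}.

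Thus, with probability at least $1/3$, $\Omega_n$ occurs and none of these events does. In that case some $i$ has $\bT(u_{i-1},u_i)\leq\delta\sigma/4$, and so
$$\bT(u_{i-1}^-,u_i^+)\leq\delta\sigma/2,\qquad u_{i-1}^-,u_i^+\in\Gamma.$$
Since $\pi(u_i-u_{i-1})=\tau n+o(n)$, the boundedness of the coefficients of $\pi$ and \eqref{directed} give $3c_0\tau n\leq|u_i-u_{i-1}|\leq2\tau n+o(n)$ for a constant $c_0$. We may assume that $\eta\leq c_0\tau/4$. The number of pairs in $\Gamma$ is bounded. Hence there are $\kappa>0$, independent of $\nu$ and $\ell$, and a deterministic site $x$ such that
\begin{equation}\label{seed}
2c_0\tau n\leq|x|\leq3\tau n,\qquad\pp\big(\bT(0,x)\leq5\delta\sigma/8\big)\geq\kappa.
\end{equation}
By \eqref{scale}, $\E|\bT(0,x)-\bar h(x)|\leq C\sigma$. So \eqref{seed} forces $\bar h(x)\leq C_3\sigma$, with $C_3=C/\kappa$.

We now use Ekeland's argument. Let $\Lambda\geq C_3$, and let $y$ minimize $\bar h(y)+\Lambda\varphi(y-x)$ over $\Z^d$. A minimizer exists because $\bar h\geq0$ and $\varphi$ tends to infinity. The subadditivity of $\varphi$ gives \eqref{stable}. Comparison with $x$ gives $\varphi(y-x)\leq C_3\sigma/\Lambda$. Therefore $|y-x|\leq(C_3/\Lambda)^2n$ and, by \eqref{scale},
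$$\E|\bT(x,y)|\leq2(C_3/\Lambda)^{4/5}\sigma.$$
Fix $\Lambda$ large in terms of $\tau,\delta$ and $\kappa$. Then $c_0\tau n\leq|y|\leq4\tau n$, and $y$ is $\Lambda$-stable because $\bar h(y)\leq\bar h(x)$. Moreover, $\pp(\bT(x,y)>\delta\sigma/8)\leq\kappa/2$. With \eqref{seed}, this gives
$$\pp\big(\bT(0,y)\leq3\delta\sigma/4\big)\geq\kappa/2.$$
Proposition \ref{pvar} and Chebyshev's inequality now imply $\bar h(y)\leq3\delta\sigma/4+o(\sigma)$. Hence $\E|\bT(0,y)|\leq\bar h(y)+\var(\T(y))^{1/2}\leq\delta\sigma$.
\end{proof}

Let $G$ be the set of the sites given by Lemma \ref{good} with $\delta=\tau^2$. If $y$ corresponds to $\ell$, then ${\rm e}(y)\leq\bar h(y)\leq\tau^2\sigma$. Thus
$$\E|\T(y)-\mu(y)|\leq2\tau^2\sigma,\qquad\ell(y)\geq\Big(1-\frac{\tau\sigma}{c_0n}\Big)\mu(y).$$
By Lemma \ref{hull}, $x_*=y_1+\dots+y_N+z$ with $y_j\in G$, $|z|\leq C\tau n$ and
$$\sum_j\mu(y_j)+\mu(z)\leq\mu(x_*)+C\tau\sigma.$$
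In particular $N\leq C/\tau$. Here $C$ does not depend on $\tau$. The triangle inequality, translation invariance and \eqref{scale} give
$$\E Z_+\leq C\tau\sigma+2N\tau^2\sigma+\E|\T(z)-\mu(z)|\leq C\tau^{2/5}\sigma.$$
Since $\E Z\geq0$, we have $\|Z\|_1\leq2\E Z_+$. As $\tau$ is arbitrary, (i) follows. \qed

\subsubsection{Proof of Proposition \ref{pZ} (ii)}
We need a local version of $|\T-\mu|$, which is also used in Section \ref{sec:lems}. For $u,v\in\R^d$, let $R=C_1|v-u|+n^{1/4}$. Let $\hat\T(u,v)$ be the minimum of $R$ and of the weights of the paths from $\lfloor u\rfloor$ to $\lfloor v\rfloor$ that stay within distance $2R$ of $\lfloor u\rfloor$. Put
$$\zeta(u,v)=|\hat\T(u,v)-\mu(v-u)|.$$
This variable depends only on $\w$ within distance $2R$ of $\lfloor u\rfloor$. By (a) and (b),
\begin{equation}\label{zeta1}
|\bT(u,v)-{\rm e}(v-u)|=\zeta(u,v)\qquad\text{on $\Omega_n$, if $|u|,|v|\leq n^2/2$}.
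\end{equation}
Let $1/(2r)\leq s\leq1$ and $|v-u|\leq Asr$. By translation invariance, \eqref{bad} and \eqref{scale},
\begin{equation}\label{zeta2}
\|\zeta(u,v)\|_*\leq C+C\sigma(s/M)^\chi\leq Cs^{2/5}Q,\qquad C=C(A).
\end{equation}
In the last step we used $\sigma\geq n^\chi$, $s/M\geq1/(2n)$ and $M^{-\chi}\leq2M^{-1/2}$.

Choose $\ell\in\kL$ with $\ell(x_*)=\mu(x_*)$. Then $Z=\bT(0,x_*)$ and $x_*$ is $1$-admissible. We use $M$ slabs for this target, and all constants below are independent of $M$. On $\Omega_n$,
$$Z\leq\sum_i\zeta_i,\qquad\zeta_i=\zeta\big((i-1)x_*/M,\ ix_*/M\big).$$
For the lower tail, note that $\tn{a_i}\leq1+\sum_j\rho_j$. So Lemma \ref{skeleton} (i), with $c\leq1$, gives on $\Omega_n$
$$-Z\leq\sum_i\big(CY(a_i)-cQ\rho_i\big)\leq Q+\sum_iW_i,\qquad W_i=\sup_a\Big(CY(a)-\frac{cQ}M\tn a\Big)_+.$$
The supremum is over the $a\in\Gamma_1$ with $|\pi(a)-\pi_i|\leq Cr$. Since $\sum_{a\in\Gamma_1}(1+\tn a/M)^{-d-1}\leq CM^d$, Lemma \ref{norm} (i) gives $\|W_i\|_*\leq CM^{1/4}Q$.

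Therefore $|Z|\leq\sum_iV_i$ on $\Omega_n$, where $V_i=\zeta_i+W_i+Q$ satisfies $\|V_i\|_*\leq CM^{-1/4}\sigma$. Each $V_i$ depends only on the $\w_x$ with $|\pi(x)-\pi_i|\leq Cr$, and $\pi_i-\pi_{i-1}\geq cr$. So the $V_i$ split into a bounded number of classes, each consisting of independent variables. By Lemma \ref{norm} (ii) and \eqref{bad},
$$\|Z\|_p\leq(CM^{-1/4}\sigma+C)p^\beta\qquad\text{for }p\geq p_1(M).$$
Fix $M$ with $CM^{-1/4}\leq1/4$. Since $\sigma\to\infty$, (ii) follows. \qed

\subsection{Proof of Lemmas \ref{chain}, \ref{compare} and \ref{skeleton}}\label{sec:lems}
\subsubsection{Proof of Lemma \ref{chain}}
Every number in $[-1,1]$ is of the form $\sum_{k\geq1}\pm2^{-k}$. So each $z\in\eta(b+E)$ can be written as
$$z=\sum_{k\geq1}\eta2^{-k}(b+w_k),$$
where the $w_k$ are vertices of $E$. Let $z_k$ be the $k$-th partial sum, with $z_0=0$. As $z$ varies, the pair $(z_{k-1},z_k)$ takes at most $2^{dk}$ values, and $z_k-z_{k-1}\in\eta2^{-k}\kC$ by \eqref{john}. Let $k_0$ be the least integer with $\eta2^{-k_0}r\leq1$. Then $|z-z_{k_0}|\leq1$.

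For $1\leq k\leq k_0$, let $\Xi_k(a)$ be the maximum of
$$\zeta(a+z_{k-1},a+z_k)+\zeta(a-z_k,a-z_{k-1})$$
over all these pairs. By \eqref{zeta2} and Lemma \ref{norm} (i), $\|\Xi_k(a)\|_*\leq C2^{k/5}(\eta2^{-k})^{2/5}Q$. Hence
$$\Xi(a)=\eta Q+Cn^{1/4}+\sum_{k=1}^{k_0}\Xi_k(a)$$
has the required norm and range of dependence.

On $\Omega_n$, go from $a$ to $a+z$ through the points $a+z_k$. Use \eqref{zeta1} for the first $k_0$ steps and (a) for the last one. This gives $\bT(a,a+z)\leq\Xi(a)$. Going through the points $a-z_k$ in reverse order gives $\bT(a-z,a)\leq\Xi(a)$. Take $a=u^-$ in the first bound and $a=u^+$ in the second. \qed

\subsubsection{Proof of Lemma \ref{compare}}
Consider the pairs $a,a'\in\Gamma_\eta$ within distance $(A+12)r$ of $x$ such that $|a'-a|\leq(A+12)sr$. For these pairs, put $F(a,a')=\zeta(a,a')+\Xi(a)+\Xi(a')$, so that $\|F(a,a')\|_*\leq Cs^{2/5}Q$. With a large constant $C_4$, define
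$$Y(x)=C_4s^{2/5}Q+\sup_{a,a'}\Big(F(a,a')-s^{2/5}Q\big(\tn{a-x}+\tn{a'-x}\big)^{1/6}\Big)_+.$$
We have $\sum_{a,a'}(1+\tn{a-x}+\tn{a'-x})^{-2d-1}\leq C\eta^{-2d}$. So Lemma \ref{norm} (i), with $q=12d+6$ and $\theta=1/(200d)$, gives the stated bound on $\|Y(x)\|_*$. The range of dependence follows from those of $\zeta$ and $\Xi$.

Put $v'=v+z$. Both $(u^-,v^+)$ and $(u^+,v'^-)$ are among the pairs above, and their points are within bounded $\tn{\cdot}$-distance of $u$ and $v$, respectively. If $C_4$ is large, then $F\leq\kE-4\eta Q$ for both pairs. By Lemma \ref{chain}, the triangle inequality and \eqref{zeta1},
\begin{align*}
\bT(u,v)&\geq{\rm e}(v^+-u^-)-F(u^-,v^+),\\
\bT(u,v')&\leq{\rm e}(v'^--u^+)+F(u^+,v'^-).
\end{align*}
Moreover,
\begin{align*}
(v-u+4\eta b)-(v^+-u^-)&\in2\eta(b+E),\\
(v'^--u^+)-(v-u+4\eta b)&\in4\eta(b+E).
\end{align*}
Since ${\rm e}$ is subadditive and ${\rm e}\leq Q$ on $b+E$, both inequalities follow. \qed

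\subsubsection{Proof of Lemma \ref{skeleton}}
(i) Let $w\in\gamma_i$ attain $\rho_i$. By \eqref{cap} and \eqref{near}, ${\rm e}(w-u_{i-1}+4b)\geq cQ\rho_i-CQ$. Apply Lemma \ref{compare} with $x=a_i$ to the pairs $(u_{i-1},w)$ and $(w,u_i)$, using ${\rm e}\geq0$ for the second. We get
\begin{align*}
\bT(u_{i-1},u_i)&=\bT(u_{i-1},w)+\bT(w,u_i)\\
&\geq cQ\rho_i-CQ-2Y(a_i)-CQ(1+\rho_i)^{1/6}.
\end{align*}
Since $Y\geq Q$, this proves (i) with a smaller $c$.

(ii) and (iii). Let $(Y_i(a))$ be a local family with $\|Y_i(a)\|_*\leq1$, and let $1\leq q\leq6$. On $\Omega_n$ we have $|\pi(a_i)-\pi_i|\leq Cr$, so we may set $Y_i(a)=0$ whenever $|\pi(a)-\pi_i|>Cr$. Since $\pi_i-\pi_{i-1}\geq cr$, the independence assumption of Lemma \ref{animal} (ii) then holds with a bounded $m_0$. Identify $\Gamma_1$ with $\Z^d$, and note that $\tn{a_{i+1}-a_i}\leq\rho_i+2$. That lemma gives, on $\Omega_n$,
\begin{equation}\label{along}
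\sum_i|Y_i(a_i)|^q\leq C\Big(M+\sum_i\rho_i\Big)+\kR,\qquad\E\kR\leq CM.
\end{equation}

Now sum (i) over $i$. Use the inequality $Y/Q\leq\kappa^{-1}+\kappa(Y/Q)^2$, valid for all $\kappa>0$, and \eqref{along} with $q=2$. On $\Omega_n$, this yields
$$c\sum_i\rho_i\leq\frac{|\bT(0,y)|}Q+\frac{CM}\kappa+C\kappa\Big(M+\sum_i\rho_i+\kR\Big).$$
For a small constant $\kappa$, the sum on the right is absorbed into the left side. Since $\E|\bT(0,y)|\leq C\sqrt MQ$, we obtain (ii). Then (iii) follows from \eqref{along}. \qed

\section{Proof of Theorem \ref{fpp}}
\begin{proof}
Let $\w_x$ consist of the weights of the $d$ edges that leave $x$ in the positive coordinate directions. Put $t(u,v)=\tau_{\{u,v\}}$ if $u$ and $v$ are neighbors, and $t(u,v)=\infty$ for other distinct sites. Then (H0) holds.

By \cite[Proposition 5.8]{Ke86}, the assumption $\pp(\tau_e=0)<p_c(d)$ gives $a_0>0$ with the following property. The probability that some self-avoiding lattice path from $0$ has at least $k$ edges and weight less than $a_0k$ is at most $Ce^{-ck}$. Dividing all weights by $a_0$ changes only the constants in the theorem, and it gives (H1). In particular, $\mu$ is a norm.

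The exponential moment gives (H3) directly. It gives (H2) by Chernoff's bound along a fixed path with $|z|$ edges. Finally, under our assumptions \cite[Theorem 1.1]{DHS14} states that
$$\pp\Big(|\T(z)-h(z)|\geq\lambda\sqrt{|z|/\log|z|}\Big)\leq Ce^{-c\lambda}\qquad(\lambda\geq0,\ |z|>1).$$
This gives (H4) for $|z|>1$, and the case $|z|=1$ follows from (H2).

Thus (H0)--(H4) hold, and Sections 2 and 3 apply without change.
\end{proof}

\end{document}
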